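\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\Bl}{\mathcal{B}}
\newcommand{\Fam}{\mathcal{G}}
\newcommand{\For}{\mathcal{F}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Invariant measures in strongly irreducible shift spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frisch, Seward and Zucker asked whether the free group $F_2$, or any other countable group, has a strongly irreducible subshift with no invariant probability measure. We prove that free groups do not: every strongly irreducible subshift over a free group carries an invariant measure of full support. The same holds over treeable groups, free-by-amenable groups and fundamental groups of closed hyperbolic $3$-manifolds. The proof extracts a canonical dominating flow from any strongly irreducible set of flows on a tree. We deduce that strongly irreducible sofic shifts over finitely generated virtually free groups have dense periodic points. We also show that this last statement fails over some residually finite groups, even for shifts of finite type.
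\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section1}

Gluing properties are a standard way to single out well-behaved symbolic systems. The best known is \emph{strong irreducibility}, which asks that any two admissible configurations can be realized together once their shapes are separated by a fixed gap. Over $\Z^d$, it is a common hypothesis in the study of entropy, embeddings and Gibbs measures. Over arbitrary countable groups, it has become a basic tool of topological dynamics, where it is used to construct proximal actions \cite{FTV} and to prove disjointness theorems \cite{GTWZ}.

In \cite{FSZ}, Frisch, Seward and Zucker constructed minimal flows without characteristic measures. They observed that their theorem would follow easily from the existence of a strongly irreducible subshift over $F_2$ with no invariant probability measure, and they posed the existence of such a subshift, over $F_2$ or any other countable group, as an open problem. They came close to an example. The subshift of $2$-to-$1$ paradoxical decompositions of $F_2$ has no invariant measure, and it allows gluing along any family of well-separated \emph{connected} shapes. Over amenable groups, every subshift has an invariant measure. To our knowledge, the problem had not been decided for any non-amenable group.

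A related question concerns periodic points. They are dense in strongly irreducible subshifts over $\Z$ \cite{Ber} and in strongly irreducible shifts of finite type over $\Z^2$ \cite{Lig}, while Hochman \cite{Hoc} found strongly irreducible subshifts over $\Z^2$ with none. Ceccherini-Silberstein and Coornaert \cite{CC} proved that a strongly irreducible shift of finite type over a residually finite group has dense periodic points, provided that it has at least one. Over a free group, the obstruction to finding that first point is exactly the lack of an invariant measure \cite{Bow,Pia}.

One step of our argument resembles an idea of Brice\~no and Pavlov \cite{BP}. To pass from the combinatorics of a homomorphism space to measures on it, they order the symbols linearly and consider the maximal configuration compatible with a boundary condition. Their \emph{unique maximal configuration property} says that this configuration exists and is insensitive to distant changes of the boundary condition. A strongly irreducible subshift comes with no order, and the ``channels'' of \cite{BP} show that distant changes can matter. However, a subshift without invariant measures carries a flow with positive divergence, and the values of a flow are linearly ordered. We consider the maximal value on an edge that is compatible with a boundary condition, and we force insensitivity by minimizing it over all distant boundary conditions. On a tree, this operation preserves gluing and divides the gap by two. After finitely many steps no gap is left, and what remains is a single flow that inherits every symmetry of the system (see Theorem \ref{dominating}).

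With this tool we settle the problem of Frisch, Seward and Zucker for free groups: every strongly irreducible subshift has an invariant measure, and even one of full support. The proof covers all groups with a co-amenable approximately treeable subgroup (see Theorem \ref{main}). We do not decide the problem for all countable groups. As a consequence, periodic points are dense in every strongly irreducible sofic shift over a finitely generated virtually free group (see Theorem \ref{periodic}). So for these groups the extra hypothesis in \cite{CC} is automatic. We show that for general residually finite groups it is not (see Proposition \ref{deligne}).

Two earlier arguments on trees are close to ours. Combining worst cases from the different branches at a vertex is the mechanism behind the determinacy method of Marks \cite{Mar}. Brandt and G\"ottlicher \cite{BG} used repeated gluing of independent branches, at a sequence of scales, to prove a locality lower bound for sinkless orientation in the online-LOCAL model. Lemma \ref{halving} can be seen as a relative of their technique for arbitrary ordered labels, which needs no symmetry between the branches.

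Section \ref{section2} fixes the notation, and Section \ref{section3} collects three standard facts about invariant measures. In Section \ref{section4}, we construct the dominating flow. In Section \ref{section5}, we apply it to approximately treeable groups, and Section \ref{section6} assembles the main theorem. In Section \ref{section7}, we turn to periodic points over free groups. Section \ref{section8} contains an application to colourings of trees and the example without periodic points.

\section{Definitions and preliminaries}\label{section2}

\subsection{Subshifts}

Let $G$ be a countable group and $\Al$ a finite set. The group acts on $\Al^G$ by $(\gamma x)(v)=x(\gamma^{-1}v)$. A \emph{subshift} is a nonempty closed invariant set $X\subseteq\Al^G$. A point is \emph{periodic} if its orbit is finite. For a finite set $F\subseteq G$ and $\alpha\in\Al^F$, we write $[\alpha]=\{x\in X: x|_F=\alpha\}$. We say that $\alpha$ \emph{occurs in $x$ at $v$} if $(v^{-1}x)|_F=\alpha$, a condition that involves only $x|_{vF}$.

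A \emph{shift of finite type (SFT)} is a subshift defined by forbidding the occurrence of finitely many finite configurations. A \emph{sofic shift} is the image of an SFT under a continuous equivariant map. All measures are Borel probability measures.

\subsection{Strong irreducibility}

Let $K\subseteq G$ be a finite symmetric set containing the identity. Two sets $A,B\subseteq G$ are \emph{$K$-apart} if $AK\cap B=\emptyset$.

\begin{definition}
A subshift $X$ is \emph{strongly irreducible with constant $K$} if, for all finite $K$-apart sets $A,B$ and all $x,y\in X$, some $z\in X$ agrees with $x$ on $A$ and with $y$ on $B$. It is \emph{strongly irreducible} if this holds for some $K$.
\end{definition}

By induction and compactness, one can then glue points of $X$ along any family of pairwise $K$-apart sets.

\subsection{Flows on trees}

Let $T$ be a locally finite tree with graph distance $\dist$. An \emph{arc} is an ordered pair $e=(u,v)$ of adjacent vertices. Its \emph{tail} is $u$ and its \emph{reverse} is $\bar e=(v,u)$. The distance between two arcs is the distance between their tails.

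Fix an integer $L\ge0$ and put $\Lambda=\{-L,\dots,L\}$. A \emph{flow} is a real function $\omega$ on the arcs such that $\omega(\bar e)=-\omega(e)$. Its \emph{divergence} at a vertex $v$ is
\[
\dv\omega(v)=\sum_{u\sim v}\omega(v,u).
\]

\begin{definition}
A nonempty set $\Omega$ of $\Lambda$-valued flows on $T$ is \emph{strongly irreducible with gap $g$} if the following holds. Whenever $A$ and $B$ are finite sets of arcs with $\dist(e,e')>g$ for all $e\in A$ and $e'\in B$, and $\omega_1,\omega_2\in\Omega$, some $\omega\in\Omega$ agrees with $\omega_1$ on $A$ and with $\omega_2$ on $B$.
\end{definition}

\section{Invariant measures}\label{section3}

\subsection{The obstruction}

The next lemma is the usual Hahn--Banach alternative. The functions that it provides form a Ponzi scheme in the sense of Block and Weinberger \cite{BlW}.

\begin{lemma}\label{ponzi}
Let $X\subseteq\Al^G$ be a subshift and $H\le G$. If $X$ has no $H$-invariant measure, then there are a finite set $S\subseteq H$ and locally constant functions $f_s:X\to\Z$, for $s\in S$, such that
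\begin{equation}\label{eq:ponzi}
\sum_{s\in S}\bigl(f_s(x)-f_s(sx)\bigr)\ge1\qquad\text{for all }x\in X.
\end{equation}
\end{lemma}

\begin{proof}
Let $V\subseteq C(X)$ be the linear span of the functions $f-f\circ s$, with $f\in C(X)$ and $s\in H$. Suppose that $V$ is disjoint from the open convex cone of strictly positive functions. Then some nonzero continuous linear functional vanishes on $V$ and is nonnegative on that cone. After normalization, it is an $H$-invariant measure.

Hence some finite sum $\sum_{s\in S}(f_s-f_s\circ s)$ is strictly positive. Rescale it so that its minimum is at least $2|S|+1$. Since $X$ is compact and totally disconnected, each $f_s$ is within uniform distance $1$ of a locally constant integer-valued function. These functions satisfy \eqref{eq:ponzi}.
\end{proof}

\subsection{Co-amenable subgroups}

A subgroup $H\le G$ is \emph{co-amenable} if there is a $G$-invariant mean on $\ell^\infty(G/H)$. Subgroups of finite index and normal subgroups with amenable quotient are co-amenable, and the relation is transitive (see \cite{MP}).

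\begin{lemma}\label{coamenable}
If $H$ is co-amenable in $G$ and a subshift $X\subseteq\Al^G$ has an $H$-invariant measure $\mu$, then $X$ has a $G$-invariant measure.
\end{lemma}

\begin{proof}
For $f\in C(X)$, the integral $\int f(\gamma x)\,d\mu(x)$ depends only on the coset $\gamma H$. Applying the invariant mean to this function of $\gamma H$ gives a positive, normalized, $G$-invariant functional on $C(X)$.
\end{proof}

\subsection{Full support}

The following marker construction is taken from \cite{FTV,FSZ}.

\begin{lemma}\label{markers}
Let $X$ be strongly irreducible, and let $\alpha\in\Al^F$, with $F$ finite and nonempty, satisfy $[\alpha]\ne\emptyset$. Then there is a strongly irreducible subshift $Y\subseteq X$ such that every $G$-invariant measure on $Y$ gives positive mass to $[\alpha]$.
\end{lemma}

\begin{proof}
Let $K$ be a constant for $X$ and put $R=FKF^{-1}$. Call $P\subseteq G$ \emph{sparse} if $u^{-1}v\notin R$ for all distinct $u,v\in P$. Equivalently, the sets $vF$, $v\in P$, are pairwise $K$-apart. A sparse set is maximal exactly when it meets $vR$ for every $v\in G$, so the maximal sparse sets form a closed invariant subset of $2^G$. Define
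\[
Y=\{y\in X:\ \alpha\text{ occurs in $y$ at every point of some maximal sparse set}\}.
\]
Then $Y$ is closed and invariant, and it is nonempty by strong irreducibility of $X$. In each $y\in Y$, the configuration $\alpha$ occurs at some point of $R$. So every invariant measure on $Y$ gives $[\alpha]$ mass at least $1/|R|$.

It remains to glue points of $Y$. Put $N=KF^{-1}RF$, and let $A_1,A_2$ be finite and $NKN^{-1}$-apart. Take $y_1,y_2\in Y$, with associated maximal sparse sets $P_1,P_2$, and set
\[
P_i'=P_i\cap A_iKF^{-1}R,\qquad A_i'=A_i\cup P_i'F\subseteq A_iN.
\]
The sets $A_1'$ and $A_2'$ are $K$-apart. In particular $P_1'\cup P_2'$ is sparse, and we extend it to a maximal sparse set $P$.

Let $v\in P\setminus(P_1'\cup P_2')$. If $v$ belonged to $A_iKF^{-1}$, then the nonempty set $P_i\cap vR$ would lie in $P_i'$, contradicting the sparseness of $P$. So $vF$ is $K$-apart from $A_i$. It follows that $A_1'$, $A_2'$ and the sets $vF$, for $v\in P\setminus(P_1'\cup P_2')$, are pairwise $K$-apart. Choose $z\in X$ that agrees with $y_i$ on $A_i'$ and in which $\alpha$ occurs at each such $v$. Then $\alpha$ occurs in $z$ at every point of $P$, so $z\in Y$.
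\end{proof}

\section{The dominating flow}\label{section4}

In this section, $T$ is a locally finite tree and $\Omega$ is a set of $\Lambda$-valued flows on $T$ that is strongly irreducible with gap $g$.

\begin{theorem}\label{dominating}
There is a flow $\omega_*$ on $T$, bounded by $L$, with the following property: for every vertex $v$ there exists $\omega\in\Omega$ such that
\begin{equation}\label{eq:dominate}
\omega(v,u)\le\omega_*(v,u)\qquad\text{for all }u\sim v.
\end{equation}
For fixed $g$ and $L$, the assignment $(T,\Omega)\mapsto\omega_*$ commutes with isomorphisms of trees. In particular, every automorphism of $T$ that preserves $\Omega$ fixes $\omega_*$.
\end{theorem}

The flow $\omega_*$ need not belong to $\Omega$. We first set up the objects used in the proof.

\subsection{Boundary conditions}

Two arcs $e$ and $e'$ \emph{face each other} if their tails are distinct and the geodesic from the tail of $e$ to the tail of $e'$ begins with $e$ and ends with $\overline{e'}$. For example, $e$ and $\bar e$ face each other, at distance $1$.

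\begin{definition}
A \emph{boundary condition} is a map $p$ from a finite set of arcs, any two of which face each other, to $\Lambda$. A flow $\omega$ \emph{satisfies} $p$ if $\omega(e)\ge p(e)$ for every arc $e$ of $p$.
\end{definition}

Thus a boundary condition prescribes lower bounds for the flow entering a region of the tree. We write $\emptyset$ for the empty boundary condition, and $t^e$ for the one that assigns the value $t$ to the single arc $e$.

For $k\ge0$, two boundary conditions $p$ and $q$ are \emph{$k$-opposed} if every arc of $p$ faces every arc of $q$ and lies at distance greater than $k$ from it. In this case, their union $pq$ is a boundary condition. We say that $p$ \emph{faces} an arc $e$ if all arcs of $p$ face $e$, and then $p\,t^e$ is a boundary condition. These notions depend only on the arcs involved and not on the values.

\begin{lemma}\label{branches}
Let $e$ and $e'$ be distinct arcs with the same tail $v$. If an arc $a$ faces $e$ and an arc $a'$ faces $e'$, then $a$ and $a'$ face each other, and
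\[
\dist(a,a')=\dist(a,e)+\dist(e',a').
\]
\end{lemma}

\begin{proof}
The tails of $a$ and $a'$ lie in different components of $T\setminus\{v\}$, so the geodesic between them passes through $v$. Its part up to $v$ begins with $a$, and its part after $v$ ends with $\overline{a'}$.
\end{proof}

\begin{definition}
A family $\Fam$ of boundary conditions is \emph{$k$-stable} if it has the following properties.
\begin{enumerate}
\item[(S1)] $\emptyset\in\Fam$, and $\Fam$ is closed under lowering values within $\Lambda$.
\item[(S2)] If $p,q\in\Fam$ are $k$-opposed, then $pq\in\Fam$.
\item[(S3)] Let $e_1,\dots,e_d$ be all the arcs with a given tail. Suppose that $p_i$ faces $e_i$ for each $i$, and that $p_1\cdots p_d\in\Fam$. Then there exists $\omega\in\Omega$ such that
\[
p_i\,\omega(e_i)^{e_i}\in\Fam\qquad\text{for all }i.
\]
\end{enumerate}
\end{definition}

In (S3), the union $p_1\cdots p_d$ is a boundary condition by Lemma \ref{branches}. The property says that a region can be cut at a vertex, with the new boundary values on all the pieces coming from a single flow of $\Omega$.

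\begin{lemma}\label{start}
The family $\Fam_0$ of boundary conditions satisfied by some flow of $\Omega$ is $k$-stable for every $k\ge g$.
\end{lemma}

\begin{proof}
Property (S1) is clear, and (S2) follows from strong irreducibility. For (S3), take any $\omega\in\Omega$ that satisfies $p_1\cdots p_d$.
\end{proof}

\subsection{Halving the gap}

\begin{lemma}\label{halving}
Let $k\ge0$ and let $\Fam$ be $(2k+1)$-stable. Then the family
\begin{equation}\label{eq:derived}
\Fam'=\{p:\ pq\in\Fam\text{ for every $q\in\Fam$ that is $k$-opposed to $p$}\}
\end{equation}
is $k$-stable and contained in $\Fam$.
\end{lemma}

\begin{proof}
Taking $q=\emptyset$ shows that $\Fam'\subseteq\Fam$.

\medskip\noindent
{\bf Property (S1).} Clearly $\emptyset\in\Fam'$. Lowering the values of $p$ does not change which $q$ are $k$-opposed to it, so $\Fam'$ inherits closure under lowering from $\Fam$.

\medskip\noindent
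{\bf Property (S2).} Let $p,p'\in\Fam'$ be $k$-opposed, and let $q\in\Fam$ be $k$-opposed to $pp'$. Since $p'\in\Fam'$, we have $p'q\in\Fam$. This boundary condition is $k$-opposed to $p$, and $p\in\Fam'$, so $pp'q\in\Fam$. Hence $pp'\in\Fam'$.

\medskip\noindent
{\bf Property (S3).} Let $e_1,\dots,e_d$ be the arcs with a given tail, let $p_i$ face $e_i$, and suppose that $p=p_1\cdots p_d\in\Fam'$.

Let $\mathcal{Q}_i$ be the set of $q\in\Fam$ that are $k$-opposed to $p_i\,0^{e_i}$. It contains $\emptyset$. For $q\in\mathcal{Q}_i$, consider the maximal value on $e_i$ that is compatible with $p_i$ and $q$:
\[
t_i(q)=\max\{t\in\Lambda:\ p_i\,q\,t^{e_i}\in\Fam\},\qquad\text{where }\max\emptyset=-\infty.
\]
The function $t_i$ takes finitely many values, so it attains its minimum at some $q_i\in\mathcal{Q}_i$.

We claim that these worst cases can be imposed simultaneously. Every arc of $q_i$ faces $e_i$ at distance at least $k+1$. By Lemma \ref{branches}, for $i\ne j$ the arcs of $q_i$ face those of $q_j$ at distance at least $2k+2$. Repeated use of (S2) for $\Fam$ gives
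\[
q_1\cdots q_d\in\Fam.
\]
Moreover, $q_i$ is $k$-opposed to $p_i$ by definition, and to $p_j$ for $j\ne i$ by Lemma \ref{branches}. So $q_1\cdots q_d$ is $k$-opposed to $p$. Since $p\in\Fam'$, we obtain
\[
(p_1q_1)\cdots(p_dq_d)\in\Fam.
\]

Each $p_iq_i$ faces $e_i$. By (S3) for $\Fam$, there exists $\omega\in\Omega$ with $p_i\,q_i\,\omega(e_i)^{e_i}\in\Fam$ for all $i$. Therefore
\[
\omega(e_i)\le t_i(q_i)\le t_i(q)\qquad\text{for all }q\in\mathcal{Q}_i.
\]
By (S1) for $\Fam$, it follows that $p_i\,q\,\omega(e_i)^{e_i}\in\Fam$ for all $q\in\mathcal{Q}_i$. This says that $p_i\,\omega(e_i)^{e_i}\in\Fam'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dominating}]
Let $m\ge0$ be the least integer with $2^m-1\ge g$. By Lemma \ref{start}, the family $\Fam_0$ is $(2^m-1)$-stable. Applying Lemma \ref{halving} $m$ times gives families
\[
\Fam_0\supseteq\Fam_1\supseteq\dots\supseteq\Fam_m,
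\]
where $\Fam_j$ is $(2^{m-j}-1)$-stable. In particular, $\Fam_m$ is $0$-stable. For an arc $e$, define
\[
\tau(e)=\max\{t\in\Lambda:\ t^e\in\Fam_m\}.
\]

Apply (S3) for $\Fam_m$ at a vertex $v$, with every $p_i$ empty. This shows that $\tau$ is well defined on the arcs with tail $v$, and that some $\omega\in\Omega$ satisfies $\omega(v,u)\le\tau(v,u)$ for all $u\sim v$.

The boundary conditions $\tau(e)^e$ and $\tau(\bar e)^{\bar e}$ are $0$-opposed, so their union belongs to $\Fam_m\subseteq\Fam_0$. It is therefore satisfied by some flow, which forces
\[
\tau(e)+\tau(\bar e)\le0.
\]
Hence $\omega_*(e)=\frac12\bigl(\tau(e)-\tau(\bar e)\bigr)$ is a flow with $\omega_*\ge\tau$, and \eqref{eq:dominate} holds.

The families $\Fam_j$, and so also $\omega_*$, are defined from $(T,\Omega,g,L)$ without any choices. This gives the statement about isomorphisms.
\end{proof}

\section{Approximately treeable groups}\label{section5}

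An \emph{invariant random forest} on a countable group $H$ is a random graph without cycles, with vertex set $H$, whose law is invariant under left multiplication. Its edges need not belong to any fixed Cayley graph. The following notion is a variant of Gaboriau's approximate dimension \cite{Gab}.

\begin{definition}
A countable group $H$ is \emph{approximately treeable} if, for every finite $D\subseteq H$ and $\varepsilon>0$, there is an invariant random forest on $H$ in which the component of the identity contains $D$ with probability greater than $1-\varepsilon$.
\end{definition}

\begin{example}\label{treeable}
Countable free groups are approximately treeable, since the Cayley graph of a free basis is an invariant spanning tree. More generally, a group is \emph{treeable} if the orbit relation of one of its free probability-preserving actions admits a treeing. A treeing gives an invariant random spanning tree, so treeable groups are approximately treeable.
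\end{example}

\begin{proposition}\label{existence}
Let $X\subseteq\Al^G$ be strongly irreducible and let $H\le G$ be approximately treeable. Then $X$ has an $H$-invariant measure.
\end{proposition}

When $H$ is a finitely generated free group, the forest in the proof can be taken to be its Cayley tree. There is then no randomness, and every vertex is good.

\begin{proof}
Suppose not, and take $S$ and $(f_s)_{s\in S}$ from Lemma \ref{ponzi}. Choose an integer $M$ with $|f_s|\le M$ for all $s$, and a finite set $W\subseteq G$ such that every $f_s(x)$ depends only on $x|_W$. Let $K$ be a constant for $X$, and put
\[
D=S\cup(WKW^{-1}\cap H).
\]
If $v,v'\in H$ and $v'\notin vD$, then $vW$ and $v'W$ are $K$-apart. Fix $\varepsilon>0$ with
\begin{equation}\label{eq:epsilon}
\varepsilon\,(|S|+1)(2M|S|+1)<1.
\end{equation}

\medskip\noindent
{\bf Step 1: The forest.} Take an invariant random forest for $D$ and $\varepsilon$. For a finite symmetric set $C\subseteq H$, let $\For$ be the invariant subforest formed by its edges $\{u,v\}$ with $u^{-1}v\in C$. Given an integer $k$, call $v\in H$ \emph{good} if
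\[
\dist_\For(v,vd)\le k\qquad\text{for all }d\in D.
\]
By monotone convergence, we can fix $C$ and $k$ so large that each vertex is good with probability greater than $1-\varepsilon$.

\medskip\noindent
{\bf Step 2: The flows.} Given $\For$ and $x\in X$, define a flow $\omega_x$ on $\For$ as follows. For each good vertex $v$ and each $s\in S$, send $f_s(v^{-1}x)$ units along the geodesic of $\For$ from $v$ to $vs$, and add up all the contributions. A vertex $v$ contributes to an arc only if it lies within distance $k$ of its tail. So $\omega_x$ is integer-valued and bounded by $L=M|S|(|C|+1)^k$. Its divergence is
\[
\dv\omega_x(v)=\sum_{s\in S}\Bigl(\mathbf 1_{\{v\text{ good}\}}\,f_s(v^{-1}x)-\mathbf 1_{\{vs^{-1}\text{ good}\}}\,f_s(sv^{-1}x)\Bigr).
\]
By \eqref{eq:ponzi}, applied to the point $v^{-1}x$, we have for every $x\in X$
\begin{equation}\label{eq:lower}
\dv\omega_x(v)\ge b(v):=
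\begin{cases}
1&\text{if $v$ and all $vs^{-1}$, $s\in S$, are good,}\\
-2M|S|&\text{otherwise.}
\end{cases}
\end{equation}

For a component $T$ of $\For$, let $\Omega_T$ be the set of restrictions to $T$ of the flows $\omega_x$, $x\in X$. We claim that $\Omega_T$ is strongly irreducible with gap $3k$. Let $A_1$ and $A_2$ be finite sets of arcs of $T$ at distance greater than $3k$ from each other. Let $U_i$ be the set of good vertices within distance $k$ of the tail of an arc of $A_i$. The restriction of $\omega_x$ to $A_i$ depends only on $x|_{U_iW}$. If $v\in U_1$ and $v'\in U_2$, then $\dist_\For(v,v')>k$, and so $v'\notin vD$ because $v$ is good. Thus $U_1W$ and $U_2W$ are $K$-apart, and the claim follows from strong irreducibility of $X$.

\medskip\noindent
{\bf Step 3: The dominating flow.} Apply Theorem \ref{dominating} to each pair $(T,\Omega_T)$, with the same $L$ and with $g=3k$. We get a flow $\omega_*$ on $\For$ that depends on $\For$ but not on a point of $X$. By \eqref{eq:dominate} and \eqref{eq:lower},
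\begin{equation}\label{eq:star}
\dv\omega_*(v)\ge b(v)\qquad\text{for all }v\in H.
\end{equation}

Left multiplication by $h\in H$ carries the flow defined by $(\For,x)$ to the flow defined by $(h\For,hx)$. Since $X$ is invariant, it carries $\Omega_T$ to $\Omega_{hT}$. So the map $\For\mapsto\omega_*$ is equivariant.

This map is also Borel. Indeed, there are countably many maps $p$ from finite subsets of $H\times H$ to $\Lambda$. The events that $p$ is a boundary condition in a component of $\For$, and that two such maps are opposed at a given distance, are Borel. Whether a boundary condition is satisfied by some $\omega_x$ depends on finitely many of the possible edges of $\For$. Finally, membership in each $\Fam_{j+1}$ is obtained from membership in $\Fam_j$ by the countable intersection in \eqref{eq:derived}.

\medskip\noindent
{\bf Step 4: Mass transport.} Put $\omega_*(u,v)=0$ when $u$ and $v$ are not adjacent in $\For$, and let $\theta(u,v)=\mathbb E\,\omega_*(u,v)$. Then $\theta(u,v)=0$ unless $u^{-1}v\in C$. By invariance and antisymmetry,
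\[
\theta(1,c)=\theta(c^{-1},1)=-\theta(1,c^{-1}).
\]
Since $C$ is symmetric, $\mathbb E\dv\omega_*(1)=\sum_{c\in C}\theta(1,c)=0$. On the other hand, \eqref{eq:star} and \eqref{eq:epsilon} give
\[
\mathbb E\dv\omega_*(1)\ge\mathbb E\,b(1)\ge1-\varepsilon\,(|S|+1)(2M|S|+1)>0.
\]
This contradiction finishes the proof.
\end{proof}

\section{Summary of implications}\label{section6}

\begin{theorem}\label{main}
Let $G$ be a countable group. Each of the following statements implies the next one.
\begin{enumerate}
\item $G$ has a co-amenable subgroup that is free or treeable.
\item $G$ has a co-amenable subgroup that is approximately treeable.
\item Every strongly irreducible subshift over $G$ has an invariant measure.
\item Every strongly irreducible subshift over $G$ has an invariant measure of full support.
\end{enumerate}
In particular, {\rm(4)} holds for every countable free group.
\end{theorem}

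\begin{proof}
The implication $(1)\Rightarrow(2)$ is Example \ref{treeable}, and $(2)\Rightarrow(3)$ follows from Proposition \ref{existence} and Lemma \ref{coamenable}. Assume (3), and enumerate the nonempty cylinder sets $[\alpha_1],[\alpha_2],\dots$ of a strongly irreducible subshift $X$, with repetitions if necessary. By Lemma \ref{markers}, there are invariant measures $\mu_n$ on $X$ with $\mu_n([\alpha_n])>0$. The measure $\sum_{n\ge1}2^{-n}\mu_n$ is invariant and has full support.
\end{proof}

\begin{example}
Besides free and treeable groups, the following groups satisfy (1).
\begin{itemize}
\item Virtually free groups, and all groups with a free normal subgroup and amenable quotient.
\item Free products $G_1*G_2$ of amenable groups, since the kernel of the map onto $G_1\times G_2$ is free.
\item Baumslag--Solitar groups. The natural map to the affine group of $\mathbb Q$ is injective on vertex stabilizers of the Bass--Serre tree, so its kernel is free.
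\item Fundamental groups of closed hyperbolic surfaces, since the kernel of a surjection onto $\Z$ is free.
\item Fundamental groups of closed hyperbolic $3$-manifolds. By Agol's theorem \cite{Ago}, such a manifold has a finite cover that fibres over the circle, so its fundamental group has a co-amenable surface subgroup.
\end{itemize}
\end{example}

\begin{note}
We do not know whether (3) holds for all countable groups, for example for $F_2\times F_2$ or $\mathrm{SL}_3(\Z)$. The proof of Lemma \ref{halving} depends on Lemma \ref{branches}, which is special to trees.
\end{note}

\section{The free group case}\label{section7}

In this section, $G$ is free on a finite set $S$. An SFT $Y\subseteq\Bl^G$ is \emph{nearest-neighbour} if it is defined by conditions $(y(v),y(vs))\in E_s$, where $E_s\subseteq\Bl\times\Bl$ for $s\in S$. The next lemma is known (see \cite{Bow,Pia}). We include the proof for completeness.

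\begin{lemma}\label{rational}
Let $Z$ be a nearest-neighbour SFT over $G$ with an invariant measure $\nu$. Then every cylinder set of positive measure contains a periodic point.
\end{lemma}

\begin{proof}
We may assume that the cylinder set is $[\beta]$, where the shape of $\beta$ is the ball $B_r$ of radius $r\ge1$ around the identity. For configurations $a,a'$ with shape $B_r$ and $s\in S$, put
\[
w(a)=\nu([a]),\qquad w_s(a,a')=\nu\{z:\ z|_{B_r}=a,\ (s^{-1}z)|_{B_r}=a'\}.
\]
By invariance,
\[
\sum_{a'}w_s(a,a')=w(a),\qquad\sum_{a}w_s(a,a')=w(a').
\]
This is a homogeneous linear system with integer coefficients. So it has a solution $n(a),n_s(a,a')$ in nonnegative integers with the same zero entries as $w(a),w_s(a,a')$.

Take a finite set $Q$ with $n(a)$ elements of \emph{type} $a$, and write $a_q$ for the type of $q\in Q$. For each $s\in S$, choose a permutation $q\mapsto qs$ that sends exactly $n_s(a,a')$ elements of type $a$ to elements of type $a'$. Since $G$ is free, these permutations define a right action on $Q$. By construction, for $s\in S\cup S^{-1}$,
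\[
a_{qs}(u)=a_q(su)\qquad\text{whenever }u,su\in B_r.
\]
Fix $q$ of type $\beta$ and define $z(v)=a_{qv}(1)$. Induction on the length of $u$ gives $z(vu)=a_{qv}(u)$ for all $v\in G$ and $u\in B_r$. So every configuration with shape $B_r$ that occurs in $z$ has positive measure, and hence $z\in Z$. Finally, $z\in[\beta]$, and the orbit of $z$ has at most $|Q|$ points.
\end{proof}

\begin{proposition}\label{sofic}
Let $X$ be a sofic shift over $G$ with an invariant measure $\mu$. Then every cylinder set of positive measure contains a periodic point.
\end{proposition}

\begin{proof}
After the usual higher block recoding, $X$ is the image of a nearest-neighbour SFT $Y\subseteq\Bl^G$ under a map $\pi:\Bl\to\Al$ applied at each site. The measure $\mu$ may fail to lift to $Y$, so we use another cover.

Let $Z$ be the nearest-neighbour SFT whose symbols are the nonempty subsets of $\Bl$ on which $\pi$ is constant, with the following rule. For all $v\in G$ and $s\in S$, the relation $E_s\cap(z(v)\times z(vs))$ must project onto both $z(v)$ and $z(vs)$. Given $z\in Z$, we can choose $y(v)\in z(v)$ successively, moving away from the identity in the Cayley tree, so that $y\in Y$. Thus $\pi$ induces a continuous equivariant map $\hat\pi:Z\to X$.

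For $x\in X$, put
\[
z_x(v)=\{y(v):\ y\in Y,\ \pi(y)=x\}.
\]
Then $z_x\in Z$ and $\hat\pi(z_x)=x$. The map $x\mapsto z_x$ is equivariant. It is Borel, since each set $\{x: b\in z_x(v)\}$ is compact. So it sends $\mu$ to an invariant measure $\nu$ on $Z$ that projects to $\mu$.

If $\mu([\alpha])>0$, then $\hat\pi^{-1}([\alpha])$ contains a cylinder set of positive $\nu$-measure. By Lemma \ref{rational}, it contains a periodic point, whose image is a periodic point in $[\alpha]$.
\end{proof}

\begin{theorem}\label{periodic}
Periodic points are dense in every strongly irreducible sofic shift over a finitely generated virtually free group.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, such a shift $X$ has an invariant measure of full support. Let $G$ be a free subgroup of finite index. Grouping the sites along a transversal identifies $X$ with a sofic shift over $G$. By Proposition \ref{sofic}, the points with finite $G$-orbit are dense, and they have finite orbit under the whole group.
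\end{proof}

Density of periodic points has the following standard consequences (see \cite[Proposition 2.1]{CC}).

\begin{corollary}
Let $X$ be a strongly irreducible sofic shift over a finitely generated virtually free group. Then every injective cellular automaton $X\to X$ is surjective, and the automorphism group of $X$ is residually finite.
\end{corollary}

\begin{note}
We do not know whether soficity can be dropped from Theorem \ref{periodic}.
\end{note}

\section{Examples}\label{section8}

Theorem \ref{dominating} also rules out strong irreducibility in situations where invariant measures do exist. Let $\Delta\ge2$, and let $\Gamma_\Delta=\langle s_1,\dots,s_\Delta\mid s_1^2,\dots,s_\Delta^2\rangle$, whose Cayley graph is the $\Delta$-regular tree $\mathbb T_\Delta$. A random colouring is \emph{finitely dependent} if, for some $k$, its restrictions to any two sets at distance greater than $k$ are independent.

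\begin{proposition}\label{colourings}
No strongly irreducible subshift over $\Gamma_\Delta$ consists of proper $\Delta$-colourings of $\mathbb T_\Delta$. In particular, $\mathbb T_\Delta$ has no $\Gamma_\Delta$-invariant finitely dependent proper $\Delta$-colouring.
\end{proposition}

\begin{proof}
Suppose that $X\subseteq\{1,\dots,\Delta\}^{\Gamma_\Delta}$ is such a subshift. For $x\in X$, define a flow by
\[
\omega_x(v,vs_i)=\mathbf 1_{\{x(v)=i\}}-\mathbf 1_{\{x(vs_i)=i\}}.
\]
Since $x$ is proper, $\omega_x(v,vs_i)=1$ for $i=x(v)$. The set $\{\omega_x:x\in X\}$ is strongly irreducible and $\Gamma_\Delta$-invariant. By \eqref{eq:dominate}, its dominating flow $\omega_*$ is at least $1$ on some arc. But $\omega_*$ is $\Gamma_\Delta$-invariant, and the element $vs_iv^{-1}$ reverses the arc $(v,vs_i)$. So $\omega_*=0$, a contradiction.

For the last statement, note that the support of an invariant finitely dependent process is a strongly irreducible subshift.
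\end{proof}

For the space of all homomorphisms to a $\Delta$-colourable graph, the failure of strong irreducibility goes back to Brightwell and Winkler \cite{BW}. The number of colours in Proposition \ref{colourings} is optimal, since $\mathbb T_\Delta$ has automorphism-invariant finitely dependent proper $(\Delta+1)$-colourings \cite{Akb}.

Our last example marks a limit of Theorem \ref{periodic}.

\begin{proposition}\label{deligne}
Over the residually finite group $G=\mathrm{Sp}_4(\Z)$, there is a strongly irreducible SFT with no periodic points.
\end{proposition}

\begin{proof}
The preimage of $G$ in the universal cover of $\mathrm{Sp}_4(\R)$ is a central extension of $G$ by $\Z$. Deligne \cite{Del} proved that each of its subgroups of finite index contains $2\Z$. Dividing by $3\Z$, we get an extension
\[
1\longrightarrow\Z/3\Z\longrightarrow E\overset{\pi}{\longrightarrow}G\longrightarrow1
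\]
in which every subgroup of finite index contains $\ker\pi$.

Fix a finite presentation of $G$ with generating set $S$, and let $\Al=\prod_{s\in S}\pi^{-1}(s)$. For each set-theoretic section $\sigma:G\to E$ of $\pi$, define $x_\sigma\in\Al^G$ by
\[
x_\sigma(v)=\bigl(\sigma(v)^{-1}\sigma(vs)\bigr)_{s\in S},
\]
and let $X$ be the set of all these points.

A point of $\Al^G$ labels the edges of the Cayley graph by elements of $E$. It belongs to $X$ exactly when the product of the labels along every closed path is trivial, where an edge crossed backwards contributes the inverse label. It suffices to check this on the translates of the defining relators, so $X$ is an SFT. The restriction of $x_\sigma$ to a set $A$ depends only on the restriction of $\sigma$ to $A\cup AS$, and sections can be prescribed independently on disjoint sets. So $X$ is strongly irreducible.

Suppose that $x_\sigma$ is fixed by a subgroup $H$ of finite index. For $h\in H$, the equality $x_\sigma(hv)=x_\sigma(v)$ gives
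\[
\sigma(hvs)\sigma(vs)^{-1}=\sigma(hv)\sigma(v)^{-1}\qquad\text{for all }v\in G,\ s\in S.
\]
So $\rho(h)=\sigma(hv)\sigma(v)^{-1}$ does not depend on $v$. It follows that $\rho:H\to E$ is a homomorphism with $\pi\circ\rho=\mathrm{id}$. Then $\rho(H)$ has finite index in $E$ and meets $\ker\pi$ trivially, a contradiction.
\end{proof}

\end{document}
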